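\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fix}{\mathrm{Fix}}

\begin{document}
\sloppy

\title{A closing lemma for relations and the failure of the dynamical Tits alternative in every finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Margulis, a group of homeomorphisms of the circle with no invariant probability measure contains a nonabelian free subgroup. Ghys conjectured that the same holds for groups of diffeomorphisms of any compact manifold. We show that this fails in class $C^r$ for every finite $r$, already in dimension three and for generators arbitrarily close to the identity. The main tool is a closing lemma, which creates a relation between two given words by a $C^r$-small perturbation of the generators while keeping all the relations created before.
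\end{abstract}

\section{Introduction}

\subsection{Context}

The Tits alternative \cite{Tits} does not hold for groups of homeomorphisms of the circle, but the following dynamical substitute does.

\begin{theorem}[\cite{Mar}]
A group of homeomorphisms of the circle either preserves a probability measure or contains a nonabelian free subgroup.
\end{theorem}

This dichotomy is now known on many spaces of dimension at most one. Malicet and Militon \cite{MM} proved it for locally monotonic homeomorphisms of any compact subset of $\R$, which extends \cite{HM}. It also holds on dendrites \cite{DM}, for almost automorphisms of trees \cite{GV1}, and on regular curves \cite{SWY}. On the circle there are probabilistic versions \cite{GV2,Choi}.

The main question, recalled in the introduction of \cite{MM}, is what happens on manifolds of higher dimension. Ghys conjectured that a finitely generated group of diffeomorphisms of a compact manifold always preserves a probability measure or contains a nonabelian free subgroup (see the survey \cite{Fis}). A counterexample has to be a nonamenable group without free subgroups. Such groups do act on the circle \cite{Mon,LM}, but those actions have a fixed point.

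\subsection{Main theorem}

\begin{theorem}\label{main}
There is a closed connected $3$-manifold $M$ with the following property. For every integer $r\geq 2$, every neighborhood of the identity in $\mathrm{Diff}^r(M)$ contains four diffeomorphisms which generate a group $G$ such that:
\begin{enumerate}
\item the group $G$ contains no nonabelian free subgroup;
\item the action of $G$ on $M$ preserves no probability measure.
\end{enumerate}
\end{theorem}

The group depends on $r$. The $C^\infty$ case of the conjecture and the case of surfaces are not settled here; see Section \ref{complements}.

Theorem \ref{main} comes from a density statement. Let $\cF$ be a smooth one-dimensional foliation of a closed Riemannian manifold $M$. Suppose that $\cF$ is minimal, that is, every leaf is dense. A section $\varphi$ of the line bundle $T\cF$ defines a map of $M$, which moves each point $x$ along its leaf in the direction of $\varphi(x)$ by the length $|\varphi(x)|$. We denote by $\cD^r$ the group of $C^r$ diffeomorphisms which arise in this way from a $C^r$ section and are increasing on each leaf.

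\begin{definition}
The foliation $\cF$ is \emph{twisted} if it is minimal and any two continuous sections of $T\cF$ have a common zero.
\end{definition}

\begin{theorem}\label{density}
Let $\cF$ be a twisted foliation of a closed $3$-manifold, let $r\geq2$ be an integer and let $S$ be a finite set. The tuples which generate a group with no nonabelian free subgroup are $C^r$-dense in $(\cD^r)^S$.
\end{theorem}

\subsection{Applications}

\subsubsection*{The counterexample}

\begin{lemma}\label{example}
Some closed connected $3$-manifold carries a twisted foliation.
\end{lemma}

\begin{proof}
Consider the Heisenberg group, that is $\R^3$ with the law
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').$$
Let $\tilde M$ be its left quotient by the lattice $\Z\times\Z\times\frac12\Z$. Right multiplication by $(t,\sqrt2\,t,t^2/\sqrt2)$ is a flow on $\tilde M$. It is minimal because its projection to the $2$-torus is minimal \cite{AGH}.

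The map $\iota(x,y,z)=(-x,-y,z+\frac14)$ induces an involution of $\tilde M$ which reverses the flow. A fixed point would give integers $m,n,k$ with $\frac14=\frac12(k-mn)$, so there is none. The orbits therefore define a minimal foliation $\cF$ of $M=\tilde M/\iota$. The sections of $T\cF$ are the functions on $\tilde M$ which are odd under $\iota$.

Two such functions without a common zero would give an odd map $\tilde M\to\mathbb S^1$. The involution acts on the circle $\{x=y=0\}$ as a half-turn, so the map would have odd degree on this circle. But twice this circle is a commutator in $\pi_1(\tilde M)$, so the degree is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(M,\cF)$ be as in the previous proof. By transversality there are four smooth sections $Y_1,\dots,Y_4$ of $T\cF$, none identically zero, with no common zero. As a function on $\tilde M$, each $Y_i$ takes both signs, so it vanishes on every half-leaf. Hence every orbit of the vector field $Y_i$ converges to a zero of $Y_i$.

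Let $f_i$ be the time-$\ep$ map of $Y_i$. By Poincar\'e recurrence, an $f_i$-invariant probability measure is carried by the zeros of $Y_i$. So $f_1,\dots,f_4$ have no common invariant probability measure. This condition is open, since a weak-$*$ limit of invariant measures is invariant under the limit maps. We take $\ep$ small and apply Theorem \ref{density}.
\end{proof}

\subsubsection*{Higher dimensions}

Letting $G$ act on the first factor of a product gives the following.

\begin{corollary}
For every finite $r$, the dynamical Tits alternative fails for finitely generated groups of $C^r$ diffeomorphisms of $M\times N$, where $N$ is any closed manifold. In particular it fails in every dimension $n\geq3$.
\end{corollary}

\subsection{The Brin--Squier argument}

Let $\F$ be the free group on $S$. A \emph{tuple} is an element $g=(g_s)_{s\in S}$ of $(\cD^r)^S$. It defines an action $w\mapsto g_w$ of $\F$. A \emph{pair} is a couple $P=(a,b)$ of noncommuting elements of $\F$, and $\Fix_g(P)$ is the set of common fixed points of $g_a$ and $g_b$. Most of the article is devoted to the next statement.

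\begin{proposition}\label{key}
Let $\cF$ be a minimal foliation of dimension one of a closed $3$-manifold, and let $r\geq2$. There is a $C^r$-dense set of tuples $g$ with the following property: for every pair $P$, some nontrivial element of $\langle P\rangle$ acts as the identity on a neighborhood of $\Fix_g(P)$.
\end{proposition}

For piecewise affine maps such a property is automatic, because groups of germs are solvable. Brin and Squier \cite{BS} used this to exclude free subgroups, and their argument adapts as follows.

We will use standard facts about a nonabelian free group. Commutation is transitive on nontrivial elements. If $h$ does not commute with $w$, neither does $hwh^{-1}$. A nontrivial normal subgroup is nonabelian, and finitely many of them have nontrivial intersection.

\begin{proof}[Proof of Theorem \ref{density}]
Let $g$ be as in Proposition \ref{key}. If it generates a group containing a free group of rank two, there is a pair $P$ such that $H=\langle P\rangle$ acts faithfully. As $\cF$ is twisted, $\Fix_g(P)$ contains a point $p$. Some $w\in H\setminus\{1\}$ acts trivially near $p$, and so do its conjugates in $H$. Replacing $P$ by a pair made of two of them, we may assume that $K=\Fix_g(P)$ has nonempty interior $O$.

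Let $N$ be the normal subgroup of the elements of $H$ which act trivially near $K$. It is nontrivial, by Proposition \ref{key} for the new pair. Fix $x\in M$. By minimality, $x$ is interior to a compact segment of leaf $J$ with both endpoints in $O$. The components of $J\setminus K$ are $H$-invariant, and the closed support of an element of $N$ meets finitely many of them. Choose $u\in N\setminus\{1\}$ for which this number is minimal.

Suppose that the support of $u$ meets a component $J_1$. The intersection is compact and $H$ has no fixed point in $J_1$, so some $h\in H$ moves it off itself. Then $h$ does not commute with $u$, and neither does $u'=huh^{-1}$. Let $Z$ be the intersection of the supports of $u$ and $u'$. We have $uu'y=u'uy$ as soon as $y$, $uy$ and $u'y$ lie outside $Z$. So $u^{-1}u'^{-1}uu'$ is trivial near $J_1$, and near every component missed by the support of $u$. This contradicts the choice of $u$.

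Hence $u$ acts trivially near $J$. Segments of leaves close to $J$ have their endpoints in $O$, so $x$ has an $H$-invariant open neighborhood on which $u$ acts trivially. Finitely many such neighborhoods cover $M$. The kernels of the actions of $H$ on them are nontrivial normal subgroups, so they have a nontrivial intersection. This contradicts faithfulness.
\end{proof}

Groups acting along the orbits of a flow were introduced in \cite{MBT}. The idea that an orientation-reversing symmetry forces fixed points goes back to \cite{HL}. Twisted foliations provide a version for two elements at a time.

\subsection{Outline of the proof}

In class $C^r$, the germs at a common fixed point satisfy no relation in general, and we have to create one. We treat the pairs one after the other, by successive perturbations in the spirit of \cite{AK}.

\begin{enumerate}
\item Where a pair moves points by a small amount $\delta$, an iterated commutator $u$ is within a high power of $\delta$ of the identity, as in \cite{Gh}. We arrange that the loop followed by a point under $u$ uses some generator at some place only once. A $C^r$-small change of this generator then makes $u$ equal to the identity on a tiny ball.
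\item We do this on infinitely many balls, which accumulate on the common fixed points. The balls are sparse, but every point with $\delta$ small is sent into one of them by a word of bounded length. Taking further commutators gives a single relation near the fixed points.
\item Each identity $u=\id$ is stored as a rule, which expresses a generator on a ball in terms of other values of the generators. Later perturbations can then be corrected so as to respect the rules.
\item The generators are no longer smooth after the first step. We control their derivatives by a gauge function whose zero set is thin along the leaves, so that later loops can be moved away from it. A random perturbation before each step provides the transversality which keeps the gauges thin.
\end{enumerate}

\section{Preliminaries}\label{pre}

From now on $M$, $\cF$ and $r$ are as in Proposition \ref{key}. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$, as well as the meaning of ``small'', may depend on the tuples, functions, words and integers chosen beforehand. They never depend on the point of $M$ or on the small parameter.

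\subsection{Paths and displacements}

Let $d$ be the distance of $M$ and $d_\cF$ the distance along the leaves. The leaves are lines. By compactness, $d\asymp d_\cF$ on pairs of points at bounded $d_\cF$-distance. We write $B(x,\rho)$ for a ball of $M$ and $I(x,\rho)$ for the interval of leaf of radius $\rho$ centered at $x$. A subset of a leaf is \emph{$\sigma$-separated} if its points are at mutual $d_\cF$-distance at least $\sigma$.

We identify an element of $\cD^r$ with its section, so that $\cD^r$ is an open set of $C^r$ sections. This gives a meaning to $f+\psi$, to $\|f-g\|_{C^r}$ and to the function $|f-g|(x)=d_\cF(f(x),g(x))$. For tuples we take the maximum over $S$.

Let $f$ be a tuple. An \emph{edge} is a couple $(s,x)\in S\times M$. It has \emph{label} $s$, \emph{source} $x$ and \emph{target} $f_s(x)$. A word $w$, possibly not reduced, is read from right to left and defines a \emph{path} from any point. At a vertex $y$, the letter $s$ uses the edge $(s,y)$ and the letter $s^{-1}$ uses the edge $(s,f_s^{-1}y)$. We denote by $|w|$ the length of $w$, and we set
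$$\Delta_w(x)=d_\cF(x,f_wx),\qquad \delta_P=\max(\Delta_a,\Delta_b)\quad\text{for }P=(a,b).$$
These functions are Lipschitz. A superscript indicates the tuple when needed.

For $w\in\langle P\rangle$ we have $\Delta_w=O(\delta_P)$ and $\delta_P\circ f_w\asymp\delta_P$. Suppose that $\delta_P(x)=\Delta_a(x)>0$. The \emph{sample of size $J$ at $x$} consists of the points $f_a^i(x)$, $1\le i\le J$; we use $b$ instead if the maximum is only attained by $\Delta_b$. These points are at distance $\asymp\delta_P(x)$ from $x$ and from each other.

Fix two noncommuting elements of the second derived subgroup of the free group of rank two. Evaluating them on a pair $P$ gives a pair $P'$. We set $P^{(0)}=P$ and $P^{(n+1)}=(P^{(n)})'$.

\begin{lemma}\label{deep}
For every tuple and every pair, $\delta_{P^{(n)}}=O(\delta_P^{2^n})$.
\end{lemma}

\begin{proof}
It suffices to treat $n=1$ and $\delta=\delta_P(x)$ small. On $I(x,O(\delta))$, the maps $f_a^{\pm1}$ and $f_b^{\pm1}$ differ by $O(\delta^2)$ from affine maps whose slopes are bounded above and below. The affine group is metabelian.
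\end{proof}

\subsection{Gauges}

A \emph{gauge} is a Lipschitz function $\theta:M\to[0,\frac12]$. Given a tuple $f$, its \emph{saturations} are the gauges
$$\theta_L=\min_{|w|\le L}\theta\circ f_w .$$

\begin{definition}
A gauge $\theta'$ is \emph{thin over} $\theta$ if there is $C\geq2$ such that, for all $x$ and $\sigma>0$, any $\sigma$-separated subset of $I(x,\theta(x)^C)$ has fewer than $C$ points where $\theta'<\sigma^C$. A gauge is \emph{thin} if it is the last term of a finite sequence of gauges which starts with the constant $\frac12$ and in which each term is thin over the previous one.
\end{definition}

If the subset has two points, then $\sigma\le 2\theta(x)^C\le 2^{1-C}$. So multiplicative constants can be absorbed by increasing $C$, and the following facts are immediate. The gauge $\ep\theta^N$ is thin over $\theta$ for $0<\ep\le1\le N$. The relation ``thin over'' is preserved when both gauges are composed with an element of $\cD^r$. If $\theta'$ is thin over $\theta$ and $\mu'$ over $\mu$, then $\min(\theta',\mu')$ is thin over $\min(\theta,\mu)$. Therefore \emph{thin gauges are stable under powers, small positive multiples, finite minima and saturations}.

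\begin{lemma}\label{stable}
Let $f$ be a tuple, $\mu$ a gauge and $L\geq0$. If $\ep$ is small and $|g-f|\le\ep\mu_L$, then $|g_w-f_w|\le C\ep\mu$ for $|w|\le L$, with $C$ independent of $\ep$ and $g$.
\end{lemma}

\begin{proof}
We have $|g_s^{-1}-f_s^{-1}|\lesssim\ep\,\mu_L\circ g_s^{-1}$. As $\mu_L$ is Lipschitz and $\ep$ is small, this gives $|g_s^{-1}-f_s^{-1}|\lesssim\ep\,\mu_L\circ f_s^{-1}$. Moreover $\mu_L\le\mu(x)$ at every vertex of the $f$-path of $w$ from $x$. The estimate follows by induction along this path.
\end{proof}

A tuple $f$ is \emph{smooth over} $\theta$ if its sections are $C^\infty$ on $\{\theta>0\}$, with $|D^jf_s|\le C_j\theta^{1-j}$ for all $j\geq1$. By the chain rule, if $\theta\geq\tau$ at the vertices of the path of $w$ from $x$, then
\begin{equation}\label{smooth}
|D^jf_w(x)|=O(\tau^{1-j})\qquad(j\geq1).
\end{equation}

\subsection{Schemes}

A \emph{rule} is a triple $(s,D,\omega)$, where $s\in S$, $D$ is a closed ball and $\omega$ is a word. A tuple $g$ \emph{satisfies} the rule if $g_s=g_\omega$ on $D$. The rule \emph{binds} the edges $(s,x)$ with $x\in D$.

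\begin{definition}
A \emph{scheme} $(f,\theta,\cR)$ consists of a tuple $f$, a thin gauge $\theta$ and a set of rules $\cR$, divided into finitely many \emph{generations} $\cR_1,\dots,\cR_m$, such that:
\begin{itemize}
\item[(S1)] $f$ is smooth over $\theta$ and satisfies the rules;
\item[(S2)] the words of the rules have bounded length, no edge is bound by two rules, and $\theta\le d(\cdot,\partial D)$ for the ball $D$ of every rule;
\item[(S3)] for every tuple $g$ with $|g-f|\le\theta$ and every $(s,D,\omega)\in\cR_i$, the $g$-path of $\omega$ from a point of $D$ has no edge bound by $\cR_1\cup\dots\cup\cR_i$.
\end{itemize}
A tuple $g$ is \emph{subordinate} to the scheme if it satisfies the rules and $|g-f|\le\theta$. A scheme $(f',\theta',\cR')$ is a \emph{refinement} if $\cR'$ equals $\cR$, possibly with new generations appended, and $|f'-f|+\theta'\le\theta$.
\end{definition}

A tuple subordinate to a refinement is subordinate to the original scheme. To check that we have a refinement, (S3) only has to be verified for the new rules.

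Let $\ell_0\geq2$ bound the lengths of the words of the rules, and let $\ell=\ell_0^m$. A path is \emph{unbound} if none of its edges is bound. Take the path of a word $w$ from $x$. Replace each edge bound by $\cR_1$ by the path of the corresponding word, then do the same with $\cR_2$, and so on, and finally reduce. By (S3) we get a reduced word $[w]_x$, of length at most $\ell|w|$, whose path from $x$ is unbound and ends at $f_wx$. We have $[vw]_x=[v]_{f_wx}[w]_x$.

By (S2), the same substitutions apply to nearby paths. Precisely, suppose that $g$ satisfies the rules and that $d(g_vy,f_vx)<\theta_{\ell|w|}(x)$ for all $|v|\le\ell|w|$. Then
\begin{equation}\label{rewrite}
g_w(y)=g_{[w]_x}(y).
\end{equation}
Likewise $[w]_y=[w]_x$ if $d(x,y)$ is less than a small multiple of $\theta_{\ell|w|}(x)$.

The next lemma says that unbound edges can be perturbed freely.

\begin{lemma}\label{repair}
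Let $(f,\theta,\cR)$ be a scheme, $\mu\le\theta$ a gauge and $\ep>0$. There is $\ep'>0$ with the following property. Let $\psi=(\psi_s)$ be $C^r$ sections whose $r$-jets vanish on $\{\mu_\ell=0\}$, with $\|\psi\|_{C^r}\le\ep'$ and $|\psi|\le\ep'\mu_\ell$. Then there is a tuple $f'$ which satisfies the rules, agrees with $f+\psi$ on unbound edges, and is such that
$$\|f'-f\|_{C^r}\le\ep,\qquad|f'-f|\le\ep\mu .$$
If $f+\psi$ is smooth over a gauge $\nu\le\theta$, then $f'$ is smooth over $\nu_\ell$, this last saturation being taken with respect to $f'$.
\end{lemma}

\begin{proof}
Start with $g=f+\psi$ and treat $\cR_m,\dots,\cR_1$ in this order. For all the rules $(s,D,\omega)$ of the current generation, replace $g_s$ by $g_\omega$ on $D$.

Suppose that before this operation $g-f$ is $C^r$-small, is bounded by a small multiple of $\mu_{j+\ell_0}$, and has zero $r$-jet where $\mu_{j+\ell_0}=0$. Then each of the finitely many sections $g_\omega-f_\omega$ is $C^r$-small. It is bounded by a small multiple of $\mu_j$ by Lemma \ref{stable}. It has zero $r$-jet where $\mu_j=0$, because $\mu_{j+\ell_0}$ vanishes along the path from such a point.

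On $\{\mu_j>0\}$, by (S2), the new difference with $f$ is locally equal to one of these sections or to the old difference. All of them have zero $r$-jet on $\{\mu_j=0\}$. So the new difference is $C^r$ and has the same three properties with $\mu_j$. Since $m\ell_0\le\ell$, all the generations can be treated.

By (S3), the edges involved in a rule are not modified once its generation has been treated. So the final tuple $f'$ satisfies all the rules. Finally, near a point where $\nu_\ell=\tau>0$, the map $f'_s$ is a composition of at most $\ell$ maps $(f_{s'}+\psi_{s'})^{\pm1}$, along a path where $\nu\geq\tau$. The last assertion follows from \eqref{smooth}.
\end{proof}

\section{Spreading a relation}\label{spreading}

In this section we show that it is enough to produce relations where a given thin gauge is not too small. We consider two tuples. Saturations are taken with respect to $f$, while words act through $g$ and displacements are those of $g$.

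We say that a pair $P$ is \emph{$(\theta,N)$-closed} if there are $w\in\langle P\rangle\setminus\{1\}$, $L\geq0$ and $\ep>0$ such that
$$g_w(x)=x\quad\text{whenever}\quad\delta_P(x)\le\min\big(\ep,\theta_L(x)^N\big).$$

\begin{proposition}\label{descent}
For every thin gauge $\theta$ there is an integer $n$ such that the following holds for all $f$, $g$ and $P$. If $P^{(n)}$ is $(\theta,6)$-closed, then a nontrivial element of $\langle P\rangle$ acts trivially near $\Fix_g(P)$.
\end{proposition}

\begin{lemma}\label{spread}
Let $Y\subset M$, $A\geq1$ and $w\in\langle P\rangle\setminus\{1\}$, and let $V$ be a finite subset of $\langle P\rangle$. Suppose that for every $x\in Y$ with $\delta_P(x)$ small and positive, there is $v\in V$ such that $g_w=\id$ on $I(g_vx,\delta_P(x)^A)$. Then some nontrivial element of $\langle P\rangle$ fixes all the points of $Y$ where $\delta_P$ is small.
\end{lemma}

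\begin{proof}
The elements $z\in\langle P\rangle$ with $\Delta_z=O(\delta_P^{A+2})$ form a normal subgroup $\mathcal N$, which is nontrivial by Lemma \ref{deep}. For $v\in V$, choose $z_v\in\mathcal N$ which does not commute with $w_v=v^{-1}wv$. Let $\mathcal N_v$ be the normal closure in $\mathcal N$ of $u_v=z_v^{-1}w_v^{-1}z_vw_v$. Choose $w^*\neq1$ in $\bigcap_v\mathcal N_v$.

Let $x\in Y$ with $\delta=\delta_P(x)$ small. If $\delta=0$ there is nothing to prove. Otherwise some $w_v$ is trivial on $I(x,\delta^{A+1})$, and $u_v$ is then trivial on $I(x,\delta^{A+1}/2)$. Each fixed conjugate of $u_v$ by an element of $\mathcal N$ fixes $x$ if $\delta$ is small. So $w^*$ fixes $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Let $\theta'$ be thin over $\theta$ with constant $C$. Let $N\geq1$ and $2^n>(2C+1)N$. We claim that if $P^{(n)}$ is $(\theta',N)$-closed, then $P$ is $(\theta,2C)$-closed. The proposition follows by applying this claim along the sequence which defines a thin gauge: for the constant gauge, a closed pair has a relation on a set $\{\delta_P\le\ep\}$.

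Let $w$ and $L$ be given by the hypothesis of the claim. Let $x$ be a point where $\delta=\delta_P(x)$ is small and $0<\delta\le\theta_L(x)^{2C}$. Take the sample $(x_i)$ at $x$, of size larger than $C$ times the number of words of length at most $L$. For each such word $v$, the points $f_vx_i$ are $\delta^2$-separated and lie in $I(f_vx,\theta(f_vx)^C)$. So fewer than $C$ of them satisfy $\theta'<\delta^{2C}$. Hence $\theta'_L(x_i)\geq\delta^{2C}$ for some $i$.

On $I(x_i,\delta^{2C+1})$ we then have $\theta'_L\geq\delta^{2C+1}$. On the same interval $\delta_{P^{(n)}}=O(\delta^{2^n})$, by Lemma \ref{deep}. So $g_w=\id$ on this interval, and Lemma \ref{spread} applies.
\end{proof}

\section{Random perturbations}\label{random}

\subsection{Statement}

\begin{definition}
A scheme $(f,\theta,\cR)$ is \emph{generic} if for every nontrivial reduced word $w$ there is $C$ with the following property. Suppose that $0<\tau\le1/C$, that $\theta_{|w|}(x)\geq\tau$, and that the path of $w$ from $x$ is unbound. Then any $\sigma$-separated subset of $I(x,\tau^2)$ has fewer than $C$ points where $\Delta_w<\sigma^C$.
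\end{definition}

\begin{proposition}\label{generic}
Every scheme $(f,\theta,\cR)$ has a generic refinement $(f',\theta',\cR)$ with $f'$ arbitrarily $C^r$-close to $f$.
\end{proposition}

We will use genericity through the following functions. Let $\lambda_k(x)$ be the minimum of $\theta_k(x)$ and of the numbers $\Delta_w(x)$, where $w$ ranges over the nontrivial reduced words of length at most $k$ whose path from $x$ is unbound. This set of words is locally constant on $\{\theta_k>0\}$, so $\lambda_k$ is a gauge. For a generic scheme there is a nondecreasing sequence of integers $\gamma(k)\geq 2$ such that:
\begin{equation}\label{lambda}
\begin{minipage}{0.85\textwidth}
if $0<\tau\le1/\gamma(k)$ and $\theta_k(x)\geq\tau$, any $\sigma$-separated subset of $I(x,\tau^2)$ has fewer than $\gamma(k)$ points where $\lambda_k<\sigma^{\gamma(k)}$.
\end{minipage}
\end{equation}
In particular $\lambda_k$ is thin over $\theta_k$, so it is thin.

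\subsection{A probability estimate}

Set $\vartheta=\theta_\ell$. Take a Whitney cover of $\{\vartheta>0\}$ by balls $B_i=B(p_i,\rho_i)$, where $\rho_i$ is a fixed small multiple of $\vartheta(p_i)$ and the balls $2B_i$ have bounded overlap. There are $O(\tau^{-3})$ balls with $\rho_i\geq\tau$.

Let $z_i$ be normal coordinates at $p_i$ divided by $\rho_i$. Let $\chi_i=\chi(z_i)$, where $\chi$ is a fixed bump function chosen so that $\chi_i=1$ on $B_i$ and $\chi_i$ is supported in $2B_i$. Let $X_i$ be a unit section of $T\cF$ on $2B_i$. We set
$$\psi_s=\ep_0\sum_i\rho_i^{r+1}\chi_i\Big(\sum_{\alpha\in\mathbb N^3}4^{-|\alpha|}\,\xi_{s,i,\alpha}\,z_i^\alpha\Big)X_i ,$$
where the $\xi_{s,i,\alpha}$ are independent and uniform in $[-1,1]$.

We have $|D^j\psi|\le C_j\ep_0\vartheta^{r+1-j}$. So for $\ep_0$ small, $\psi$ satisfies the assumptions of Lemma \ref{repair} with $\mu=\theta$, and $g=f+\psi$ is a tuple which is smooth over $\vartheta$. All these bounds are uniform in $\xi$. In the next lemma, paths and displacements are those of $g$.

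\begin{lemma}\label{proba}
Almost surely, for every nontrivial reduced word $w$ there is $C$ such that the following holds for small $\tau$. If $\vartheta\geq\tau$ at the vertices of the path of $w$ from $x$, then $\sup_{I(x,\tau^2)}\Delta_w\geq\tau^C$.
\end{lemma}

\begin{proof}
Fix $w$, of length $n$. We may restrict to $\tau$ of the form $2^{-j}$. By the Borel--Cantelli lemma, it is enough to show that the statement fails for a given $\tau$ with probability $O(\tau)$. Let $A$ be a large integer, to be chosen. Set $\eta_0=\tau^3$ and $\eta_k=\eta_{k-1}^A$, and suppose that $\Delta_w<\eta_n$ on $I(x,\tau^2)$ for some $x$ as in the statement.

\emph{Four almost closed loops.} Put a regular grid with a large bounded number of points on $I(x,\tau^2)$. The $i$-th vertices of the paths of $w$ from the grid points are at mutual distances $\gtrsim\tau^2$. So each of these paths comes close to a bounded number of the others only, a bound being $(n+1)^2$. We can thus choose $3n^2+1$ grid points whose paths are at mutual distances $\gtrsim\tau^2$.

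On each of these paths, let $k$ be the first index such that the $k$-th vertex is at $d_\cF$-distance less than $\eta_k$ from an earlier vertex, say the $i$-th. Four of the paths have the same couple $(i,k)$. We keep their first $k$ edges, and we set $\eta=\eta_{k-1}$.

On one such path the vertices of index less than $k$ are $\eta$-separated. Suppose that an earlier edge with the same label as the last edge had its source very close to that of the last edge, compared with $\eta$. The targets would be close too. One endpoint of this earlier edge would then be the vertex of index $k-1$, playing the same role as for the last edge. This would be a cancellation in $w$. So the source of each of the four last edges is at distance $\gtrsim\eta$ from the sources of all other edges of the four paths with the same label.

Now replace $x$ by a point of a fixed $\eta^A$-net of $M$, moving the grid with it. Denote by $F_1,\dots,F_4$ the signed distances along the leaf between the vertices of indices $i$ and $k$ of the four paths. We obtain the following event:
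\begin{itemize}
\item the sources of the four last edges lie in given balls of the cover, of radii $\gtrsim\tau$;
\item each of them is at distance at least $\eta^2$ from the sources of the other edges with the same label;
\item $|F_l|=O(\eta^A)$ for $l=1,\dots,4$.
\end{itemize}
For given $k$, the number of choices for the net point, the grid points, the index $i$ and the four balls is $O(\eta^{-3A}\tau^{-12})=O(\eta^{-3A-4})$.

\emph{Probability of one event.} Condition on all the variables, except those which belong to the four given balls and have $|\alpha|\le4n$. Then $F=(F_1,\dots,F_4)$ is a map with bounded $C^2$ norm, defined on a cube of bounded dimension.

At a point of the event, consider the $l$-th last edge and its ball. There is a product of at most $4n$ affine functions which equals $1$ at the source of this edge and vanishes at the other sources with the same label in the doubled ball. Its coefficients are $O(\eta^{-8n})$. Varying $\xi$ in this direction changes only $F_l$ at first order, at a rate $\gtrsim\tau^{r+1}$. So $DF$ has a right inverse of norm at most $\eta^{-B}$, where $B$ depends only on $n$ and $r$. Hence one of the $4\times4$ minors of $DF$ has absolute value $\gtrsim\eta^{4B}$.

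Fix this minor and the variables which do not appear in it. Cut the remaining $4$-cube into $O(\eta^{-20B})$ cubes of side $\eta^{5B}$. On a small cube where the minor is that large at one point, $F$ is injective with Jacobian $\gtrsim\eta^{4B}$. The event therefore has probability $O(\eta^{4A-24B})$.

Summing over the events gives $O(\eta^{A-24B-4})$. We take $A\geq24B+5$.
\end{proof}

\subsection{Proof of Proposition \ref{generic}}

Fix $\xi$ as in Lemma \ref{proba}. Let $f'$ be given by Lemma \ref{repair}, with $\mu=\theta$ and $\ep\le\frac12$. Let $\theta'=\frac12\vartheta_\ell$, where the saturation is taken with respect to $f'$. Then $(f',\theta',\cR)$ is a refinement.

Let $w$, $x$ and $\tau$ be as in the definition of genericity for this scheme, with $\tau$ small. The $f'$-paths of $w$ from the points of $I(x,\tau^2)$ are unbound, so they are $g$-paths. Let $\varphi$ be the signed displacement of $w$ on this interval. We have $\sup|\varphi|\geq\tau^C$ by Lemma \ref{proba}, where $C$ may be taken to be an integer at least $2$. We also have $|\varphi^{(C)}|=O(\tau^{1-C})$ by \eqref{smooth}.

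If $|\varphi|\le e$ at $C$ points which are $\sigma$-separated, Lagrange interpolation gives
$$\tau^C\le\sup|\varphi|\lesssim e\,\sigma^{-C}+\tau^{C+1}.$$
Since $\sigma\le2\tau^2$, this implies $e\geq\sigma^{3C}$. \qed

\section{The closing lemma}\label{closing}

\begin{proposition}\label{closinglemma}
Let $(f,\theta,\cR)$ be a generic scheme and let $P$ be a pair. There is a refinement $(f',\theta',\cR')$, with $f'$ arbitrarily $C^r$-close to $f$, such that $P$ is $(\theta,6)$-closed for every tuple $g$ subordinate to it. Here the saturations of $\theta$ are taken with respect to $f$.
\end{proposition}

Until Section \ref{newscheme}, words act through $f$, and we write $wx$ for $f_w(x)$. We set $P=(a,b)$ and $\delta(x)=\delta_P(x)$.

\subsection{Choice of the words}

A point $x$ is \emph{active} if $[a]_x$ and $[b]_x$ do not commute. In this case $a\mapsto[a]_x$, $b\mapsto[b]_x$ defines an injective homomorphism $w\mapsto\bar w$ from $\langle P\rangle$ to $\F$. Only finitely many such homomorphisms occur, and the choices below are made for all of them at once. For each integer $k_j$ chosen below, we set $E_j=2\gamma(k_j)+1$.

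\begin{enumerate}
\item Let $t$ be the first element of $P'$. Write $\bar t=\kappa^{-1}t_0\kappa$ without cancellation, with $t_0$ cyclically reduced. Choose $k_1\geq\max(\ell|a|,\ell|b|,|\bar t|)$.

\item By Lemma \ref{deep}, the second derived subgroup of $\langle P\rangle$ contains an element $c_1$ which does not commute with $t$ and satisfies $\Delta_{c_1}=O(\delta^{E_1+1})$. Let $c=t^{-J}c_1t^J$, and let $q$ be the reduced form of $\kappa\bar c\kappa^{-1}$. The element $\kappa\bar c_1\kappa^{-1}$ does not commute with $t_0$, so the cancellation in $t_0^{-J}(\kappa\bar c_1\kappa^{-1})t_0^J$ is bounded independently of $J$. We take $J$ so large that $q$ ends with $t_0$ on the right. Then \emph{the path of $t_0$ from any point is an initial part of the path of $q$}. We still have $\Delta_c=O(\delta^{E_1+1})$. Choose $k_2\geq\max(k_1,|q|)$.

\item Choose $h\neq1$ in the second derived subgroup of $\langle P\rangle$, with $\Delta_h=O(\delta^{E_2+2})$. Choose $k_3\geq\max(k_2,|\bar h|)$.

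\item Set $k=k_1+k_2+1$, $A=E_1(E_3+2)$ and $A'=A(2E_1+r+2)$.

\item Define $u_0=c$ and $u_{j+1}=(tu_j^{-1}t^{-1})u_j$. Let $u=u_n$, with $n=2(A'+r)$. By induction,
\begin{equation}\label{engel}
u=Zc,\qquad Z\text{ a product of elements }t^jc^{\pm1}t^{-j},\ 1\le j\le n.
\end{equation}
The conjugates $t^jct^{-j}$ are free generators of the group they generate, so $u\neq1$.

\item Let $n'$ be the number of letters $t^{\pm1},c^{\pm1}$ in \eqref{engel}, and let $L=n'k_2+2k+k_3+\ell$.
\end{enumerate}

Note that $\lambda_{k_1}\le\delta$ at active points. A point $x$ is \emph{regular} if it is active and $0<\delta(x)\le\theta_{3L}(x)^4$.

\begin{lemma}\label{local}
Fix $R\geq1$ and $w\in\langle P\rangle$. Let $x$ be regular with $\delta=\delta(x)$ small. Then $[w]_y=\bar w$ for all $y\in B(x,R\delta)$. Moreover, on this ball, in a foliated chart rescaled by $1/\delta$:
\begin{enumerate}
\item if $w$ is in the second derived subgroup, then $f_w=\id+O(\delta^{1/2})$ in every $C^j$ norm;
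\item $f_u=\id+O(\delta^{(n+1)/2})$ in the $C^r$ norm.
\end{enumerate}
\end{lemma}

\begin{proof}
The words $[a]_y$ and $[b]_y$ are constant on a ball of radius $\asymp\delta^{1/4}$ around $x$, and $a,b$ move the points of $B(x,O(\delta))$ by $O(\delta)$. This gives the first assertion.

By \eqref{smooth} with $\tau\asymp\delta^{1/4}$, the derivatives of order $j\geq2$ of the rescaled maps $f_a,f_b$ are $O(\delta^{3(j-1)/4})$. So on bounded sets these maps are $O(\delta^{1/2})$-close, in every $C^j$ norm, to affine maps of the form
$$(x_1,x_2,x_3)\mapsto(\alpha_1x_1+\alpha_2x_2+\alpha_3x_3+\alpha_4,\ x_2,\ x_3)$$
which stay in a compact family. Such maps form a metabelian group, and this proves the first item.

If two maps are $\ep_1$- and $\ep_2$-close to the identity in $C^{j+1}$, their commutator is $O(\ep_1\ep_2)$-close to it in $C^j$, on a slightly smaller ball. Applying this $n$ times gives the second item.
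\end{proof}

A regular point $p$ is \emph{good} if
$$\lambda_{k_j}(vp)\geq\delta(p)^{E_j}\qquad\text{for }j=1,2\text{ and all }|v|\le2L.$$
A point $z$ is \emph{very good} if all the points of $B(z,\delta(z)^{E_2+1})$ are good and $\Delta_h(z)\geq\delta(z)^{E_3}$.

\begin{lemma}\label{good}
There is $J'$ with the following property. If $x$ is active, $\delta(x)$ is small and $0<\delta(x)\le\theta_{3L}(x)^5$, then the sample of size $J'$ at $x$ contains a very good point.
\end{lemma}

\begin{proof}
Let $\delta=\delta(x)$. For $|v|\le2L$, the image of the sample by $v$ is $\delta^2$-separated and lies in $I(vx,\delta^{2/5})$. Apply \eqref{lambda} with $\tau=\delta^{1/5}$. If $J'$ is large, some point $z$ of the sample satisfies $\lambda_{k_j}(vz)\geq\delta^{E_j-1}$ for $j=1,2,3$ and all $|v|\le2L$. Now $\delta(z)\asymp\delta$, all our functions are Lipschitz, and $\Delta_h(z)\geq\lambda_{k_3}(z)$ by Lemma \ref{local}. So $z$ is very good.
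\end{proof}

\subsection{Closing one loop}

\begin{lemma}\label{oneloop}
Let $p$ be a good point with $\delta=\delta(p)$ small. There are $s\in S$ and words $\beta,\omega$, with $|\beta|\le k$ and $|\omega|\le n'k_2$, such that the following holds for $y=\beta p$.
\begin{enumerate}
\item In $\F$, we have $\beta\bar u\beta^{-1}=(\omega^{-1}s)^{\pm1}$.
\item The edge $(s,y)$ and the path of $\omega$ from $y$ are unbound. The edges of this path with label $s$ have their sources at distance at least $\delta^{E_2+1}$ from $y$.
\item On $B(y,\delta^2)$, we have $\|f_s-f_\omega\|_{C^r}\le\delta^{A'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\kappa\bar u\kappa^{-1}$ according to \eqref{engel}, as a non-reduced product of blocks $t_0^{\pm1}$ and $q^{\pm1}$. Consider its path $\Gamma$ from $p'=\kappa p$. It is unbound by Lemma \ref{local} and regularity.

Since $p$ is good, $\Delta_t(p)\geq\delta^{E_1}$. Orient the leaf so that $t_0p'$ lies to the right of $p'$. The first block of $\Gamma$ is the path of $q$ from $p'$. Let $(s,y)$ be an edge of this block whose source is as far to the right as possible.

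The word $q$ is reduced, has length at most $k_2$, and its path is unbound. So the vertices of the first block are $\delta^{E_2}$-separated, because $p$ is good. In particular the other edges of this block with label $s$ have their sources at distance $\gtrsim\delta^{E_2}$ from $y$.

The word $q$ moves the points of $I(p',O(\delta))$ by $O(\delta^{E_1+1})$. By \eqref{engel}, each later block is therefore the path of $t_0$ or of $q$, possibly reversed, from a point at distance $O(\delta^{E_1+1})$ from some $t_0^{-j}p'$ with $j\geq1$. This point lies to the left of $p'$, at distance $\gtrsim\delta^{E_1}$. The path of $t_0$ is part of the path of $q$, and our maps are increasing and bi-Lipschitz on the leaf. So every source in a later block lies to the left of a source of the first block, and thus of $y$, at distance $\gtrsim\delta^{E_1}$.

We now permute the word cyclically, so as to isolate the letter which uses $(s,y)$. This gives $\beta$ and $\omega$ satisfying the first item. By Lemma \ref{local}, $\Gamma$ closes up to an error $O(\delta^{A'})$. So the path of $\omega$ from $y$ is $O(\delta^{A'})$-close to the rest of $\Gamma$, which gives the second item.

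Near $y$ we have $f_s=f_\omega f_\beta f_u^{\pm1}f_\beta^{-1}$. In charts rescaled by $1/\delta$, the maps $f_\omega$ and $f_\beta^{\pm1}$ have bounded $C^{r+1}$ norms, by \eqref{smooth}. So $f_s-f_\omega=O(\delta^{(n+1)/2})$ in the rescaled $C^r$ norm. Undoing the rescaling costs a factor of at most $\delta^{1-r}$, and the third item follows from the choice of $n$.
\end{proof}

\subsection{Choosing the loops}

We have to close many loops without interference. We use Haxell's theorem \cite{Hax}: if the vertices of a finite graph of degree at most $\Theta$ are partitioned into classes of cardinality at least $2\Theta$, then one can choose one vertex in each class so that no two chosen vertices are adjacent.

Let $\Lambda\geq1$ be a Lipschitz constant for all the words of length at most $2L$. The \emph{scale} of a very good point $z$ is the power of two $\rho$ such that $\rho/2<\delta(z)^A\le\rho$.

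\begin{lemma}\label{select}
There is an integer $W$ such that, for every small $\delta_0>0$, there is a set $\mathcal P$ of good points, with $\delta\le2\delta_0$ on $\mathcal P$ and with radii $\rho_p\asymp\delta(p)^A$, which satisfies the following.
\begin{enumerate}
\item If $p\neq p'$ and $|v|,|v'|\le L$, then $d(vp,v'p')>10\Lambda\max(\rho_p,\rho_{p'})$.
\item If $z$ is very good and $\delta(z)\le\delta_0$, there are $p\in\mathcal P$ and $|i|\le2W$ such that $\rho_p$ is the scale of $z$ and $d(h^iz,p)\le\rho_p/(5\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the number of reduced words of length at most $2L$. Set $T=12Q$ and $L'=4L+T|h|$. Let $\Lambda'$ be a large constant which depends only on $\Lambda$ and on the Lipschitz constants of the words of length at most $L'$. The integer $W\geq T$ is chosen below, and $\delta_0$ is chosen after it. We only consider very good points with $\delta\le\delta_0$.

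The \emph{tube} of a very good point $z$ is $\{hz,\dots,h^Wz\}$. It lies in $B(z,\delta(z)^{E_2+1})$, so it consists of good points. These points are at mutual distances at least $\delta(z)^{E_3+1}$. For each scale $\rho$, choose a maximal family of very good points of scale $\rho$ whose tubes are at mutual distances at least $\rho/(10\Lambda)$. We will select one point $p$ in each of these finitely many tubes, and set $\rho_p=\rho$.

The second item then holds whatever the selection. Indeed, by maximality, the tube of any very good point of scale $\rho$ comes within $\rho/(10\Lambda)$ of a tube of the family. Moreover the maps $h^i$, $|i|\le W$, are $2$-Lipschitz there by Lemma \ref{local}.

We proceed by decreasing scales, and we impose two conditions on distinct selected points $p,p'$:
\begin{itemize}
\item[(a)] if $\rho_{p'}>\rho_p$, then $d(vp,p')>10\Lambda^2\rho_{p'}$ for all $|v|\le2L$;
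\item[(b)] if $\rho_{p'}=\rho_p$, then $d(vp,p')>\Lambda'\rho_p$ for all $|v|\le L'$.
\end{itemize}
They imply the first item. Suppose that the selection has been made at the scales larger than $\rho$, and consider the tube of a point $z$ of scale $\rho$. We claim that (a) excludes at most half of its points.

Fix $v$, and suppose that $p=h^iz$ violates (a) with $v$ and a selected point $p'$. We make three observations.

First, $d(vz,p')=o(\delta(p'))$, because $\delta(z)\lesssim\delta(p')$. So $\delta(p')=(1+o(1))\delta(vz)$, and $\rho_{p'}$ takes at most three values, which depend only on $v$ and $z$.

Second, $p$ is at distance $O(\rho_{p'})$ from $v^{-1}p'$. Since $p'$ is good and $p$ is active,
$$\delta(p)\geq\lambda_{k_1}(p)\geq\tfrac12\delta(p')^{E_1}.$$
Hence $\rho_{p'}=O(\delta(z)^{A/E_1})=O(\delta(z)^{E_3+2})$. This is much smaller than the distances between the points of the tube. So $p'$ excludes no other point of the tube by means of $v$.

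Third, suppose that $h^{i'}z$ is excluded by means of $v$ by another point $p''$ of the same scale as $p'$. If $|i'-i|\le T$, the word $vh^{i'-i}v^{-1}$ sends $p'$ within $\Lambda'\rho_{p'}$ of $p''$, provided that $\Lambda'$ is large enough. This contradicts (b).

At most $3Q(W/T+1)\le W/2$ points of the tube are therefore excluded, which proves the claim.

Now join two remaining points of different tubes of scale $\rho$ if they violate (b), in one order or the other. All these points are at mutual distances at least $\rho/(10\Lambda)$. So the degree of this graph is bounded by a number $\Theta$ which does not depend on $W$ or $\rho$. We take $W\geq4\Theta$ and apply Haxell's theorem.
\end{proof}

\subsection{The new scheme}\label{newscheme}

For $p\in\mathcal P$, let $s_p,\beta_p,\omega_p,y_p$ be given by Lemma \ref{oneloop}. Let $D_p$ be the closed ball of center $y_p$ and radius $\rho_p$. Choose a bump function $\chi_p$ which equals $1$ on $D_p$, is supported in $B(y_p,2\rho_p)$, and satisfies $|D^j\chi_p|=O(\rho_p^{-j})$. We set
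$$\psi_s=\sum_{p:\ s_p=s}\chi_p\cdot(f_{\omega_p}-f_s).$$
The terms have disjoint supports, and the $C^r$ norm of the term of index $p$ is $O(\delta(p)^{A'-Ar})$. So the sum converges in $C^r$, and its norm tends to $0$ with $\delta_0$.

Consider the thin gauges
$$\vartheta=(\lambda_{k_1})_k,\qquad\mu=\lambda_{k_1}^{2A},\qquad\mu_k=\vartheta^{2A}.$$
As $p$ is good, $\mu_{k+\ell}\gtrsim\delta(p)^{2AE_1}$ on $B(y_p,2\rho_p)$. On this ball $|\psi|\le\delta(p)^{A'}$. Given a small $\ep>0$, we can thus choose $\delta_0$ so that Lemma \ref{repair} applies to $\psi$ and to the gauge $\mu_k$. We obtain a tuple $f'$ which satisfies $\cR$, with
$$\|f'-f\|_{C^r}\le\ep,\qquad|f'-f|\le\ep\mu_k .$$

Let $\cR'$ be $\cR$ with a last generation made of the rules $(s_p,D_p,\omega_p)$. The edges which they bind are unbound for $\cR$, because $\theta(y_p)\gg\rho_p$.

The $f$-path of $\omega_p$ from a point of $D_p$ stays within $\Lambda\rho_p$ of the path from $y_p$. We use the second item of Lemma \ref{oneloop}, the first item of Lemma \ref{select}, and the regularity of $p$. They show that every edge of this path is at distance more than $\rho_p$ from the edges with the same label which are bound by $\cR'$ or modified by $\psi$. So this path is also the $f'$-path, and $f'$ satisfies the new rules.

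It remains to define the gauge. Let
$$\nu=\min\Big(\vartheta,\ \inf_{p\in\mathcal P}d(\cdot,\partial D_p)\Big).$$

\begin{lemma}
The gauge $\nu$ is thin, and $f+\psi$ is smooth over $\nu$.
\end{lemma}

\begin{proof}
We show that $\nu$ is thin over $\vartheta$. Let $\tau=\vartheta(x)>0$ and let $C$ be large. We have $\vartheta(y_p)\le\lambda_{k_1}(p)\le\delta(p)$. So a ball $D_p$ at distance at most $2\tau^C$ from $x$ satisfies $\delta(p)\gtrsim\tau$, and hence $\rho_p\gtrsim\tau^A\gg\tau^C$. The doubled balls are disjoint, so there is at most one such $D_p$.

Along $I(x,\tau^C)$, the function $d(\cdot,y_p)^2-\rho_p^2$ has second derivative at least $1$. Among three $\sigma$-separated points of this interval, it thus has absolute value at least $\sigma^2/4$ at one of them. This point is at distance at least $\sigma^2/4$ from $\partial D_p$. The other balls are at distance at least $\tau^C\geq\sigma/2$, and $\vartheta\geq\tau/2$ on the interval. This proves that $\nu$ is thin.

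The same argument shows that the supports of the $\chi_p$ are locally finite in $\{\nu>0\}$. On $B(y_p,2\rho_p)$ we have $\nu\le\rho_p$. On this ball $|D^j\psi|=O(\rho_p^{1-j})$, by \eqref{smooth} and because $|f_{\omega_p}-f_{s_p}|\le\rho_p$.
\end{proof}

We set $\theta'=\ep''\min(\mu_k,\nu_L)$, where $\nu_L$ is saturated with respect to $f'$ and $\ep''\le\ep$ is small. This gauge is thin, and $f'$ is smooth over it by Lemma \ref{repair}. Axiom (S2) is clear. If $|g-f'|\le\theta'$, Lemma \ref{stable} shows that the $g$-path of $\omega_p$ from $x\in D_p$ stays within $\nu(x)\le\rho_p$ of the $f'$-path. This gives (S3). So $(f',\theta',\cR')$ is a refinement of $(f,\theta,\cR)$.

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{closinglemma}]
Let $g$ be subordinate to $(f',\theta',\cR')$. Then $|g-f|\le2\ep\mu_k$. As $\ep$ is small, Lemma \ref{stable} gives
\begin{equation}\label{close}
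|g_w-f_w|\le\mu=\lambda_{k_1}^{2A}\qquad\text{for }|w|\le k .
\end{equation}
Let $x$ be a point where $\delta^g=\delta^g_P(x)$ is small and $0<\delta^g\le\theta_{3L}(x)^6$. We check the assumption of Lemma \ref{spread} at $x$, for the word $u$ and the exponent $A+1$.

By \eqref{close} and \eqref{rewrite}, we have $g_a=g_{[a]_x}$ and $g_b=g_{[b]_x}$ on a ball of radius $\asymp\theta_{3L}(x)$ around $x$. Let $\bar u$ be the word obtained from $u$ by substituting $[a]_x$ for $a$ and $[b]_x$ for $b$. Then $g_u=g_{\bar u}$ on $B(x,R\delta^g)$, for any fixed $R$. If $x$ is not active, then $\bar u=1$ and we are done.

Suppose that $x$ is active. Then $\lambda_{k_1}(x)\le\delta(x)$, so $\delta^g\asymp\delta(x)$ by \eqref{close}. Hence Lemma \ref{good} applies to $x$. Combining it with Lemma \ref{select}, we find $p\in\mathcal P$ and a word $v\in\langle P\rangle$ from a fixed finite list, of the form $h^ja^i$ or $h^jb^i$, such that
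$$d(f_vx,p)\le\frac{\rho_p}{5\Lambda},\qquad\rho_p\asymp\delta(x)^A .$$
On $B(x,O(\delta(x)))$ all the points are active, so $\mu=O(\delta(x)^{2A})$ there. By \eqref{close}, applied to $a^{\pm1}$ and $b^{\pm1}$, the point $g_vx$ is at distance $o(\rho_p)$ from $f_vx$.

By \eqref{close} again, $g_{\beta_p}$ maps $B(p,\rho_p/(4\Lambda))$ into $D_p$. On $D_p$ we have $g_{s_p}=g_{\omega_p}$. The first item of Lemma \ref{oneloop} then shows that $g_u=g_{\bar u}=\id$ on $B(p,\rho_p/(4\Lambda))$. This ball contains $I(g_vx,(\delta^g)^{A+1})$, and Lemma \ref{spread} concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Smooth tuples are dense, and a smooth tuple $f$ defines a scheme $(f,\frac12,\emptyset)$. Enumerate the pairs as $P_1,P_2,\dots$

At the $i$-th step, we first pass to a generic refinement of the current scheme, by Proposition \ref{generic}. Let $n_i$ be the integer given by Proposition \ref{descent} for its gauge. We then refine again, applying Proposition \ref{closinglemma} to the pair $P_i^{(n_i)}$.

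Choose the $C^r$ sizes of these perturbations with an arbitrarily small sum. The tuples then converge in $C^r$ to a tuple $g$, as close to $f$ as we wish. Rules and pointwise inequalities pass to the limit, so $g$ is subordinate to all the schemes. By Propositions \ref{closinglemma} and \ref{descent}, for each $i$ a nontrivial element of $\langle P_i\rangle$ acts trivially near $\Fix_g(P_i)$.
\end{proof}

\section{Complements}\label{complements}

\subsection{Dense subgroups}

A dense subgroup of a connected nonsolvable Lie group contains a dense free subgroup \cite{BG}. The groups $\cD^r$ behave in the opposite way.

\begin{proposition}
If $\cF$ is twisted and $2\le r<\infty$, then $\cD^r$ has a countable dense subgroup which contains no nonabelian free subgroup.
\end{proposition}

\begin{proof}
Adding to a scheme a new letter, represented by any smooth element of $\cD^r$, gives a scheme. In the proof of Proposition \ref{key}, we add one letter at each step, running through a dense sequence of smooth elements. We enumerate the pairs so that each one is treated after its letters have appeared. We also arrange that the $i$-th generator is moved by less than $1/i$ in total. The limit group is dense, and the proof of Theorem \ref{density} applies to it.
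\end{proof}

\subsection{Remaining cases}

The finiteness of $r$ is used in one place: the length of the commutator $u$ in Lemma \ref{oneloop} grows with $r$. This is not only a matter of estimates. In class $C^\infty$, the conclusion of Proposition \ref{key} would force the Taylor series of any two elements at a common fixed point to satisfy a relation. A $C^\infty$ version of the construction would therefore produce groups of formal diffeomorphisms without free subgroups, and we do not know how to obtain enough of them.

The dimension is used through the existence of a twisted foliation. A minimal foliation of a closed surface is an orientable foliation of the torus, so it is never twisted. Ghys's conjecture is thus left open in class $C^\infty$, and for surfaces in every regularity.

\begin{thebibliography}{99}

\bibitem{AK} D. Anosov and A. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

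\bibitem{AGH} L. Auslander, L. Green and F. Hahn, \emph{Flows on homogeneous spaces}, Ann. of Math. Studies 53, Princeton, 1963.

\bibitem{BG} E. Breuillard and T. Gelander, \emph{On dense free subgroups of Lie groups}, J. Algebra 261 (2003).

\bibitem{BS} M. Brin and C. Squier, \emph{Groups of piecewise linear homeomorphisms of the real line}, Invent. Math. 79 (1985).

\bibitem{Choi} I. Choi, \emph{Pivoting technique for the circle homeomorphism group}, arXiv:2504.02788.

\bibitem{DM} B. Duchesne and N. Monod, \emph{Group actions on dendrites and curves}, Ann. Inst. Fourier 68 (2018).

\bibitem{Fis} D. Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem{GV1} M. Gilabert Vio, \emph{Dynamical Tits alternative for groups of almost automorphisms of trees}, arXiv:2412.08784.

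\bibitem{GV2} M. Gilabert Vio, \emph{Probabilistic Tits alternative for circle diffeomorphisms}, arXiv:2412.08779.

\bibitem{Hax} P. Haxell, \emph{A note on vertex list colouring}, Combin. Probab. Comput. 10 (2001).

\bibitem{HM} S. Hurtado and E. Militon, \emph{Distortion and Tits alternative in smooth mapping class groups}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{HL} J. Hyde and Y. Lodha, \emph{Finitely generated infinite simple groups of homeomorphisms of the real line}, Invent. Math. 218 (2019).

\bibitem{LM} Y. Lodha and J. T. Moore, \emph{A nonamenable finitely presented group of piecewise projective homeomorphisms}, Groups Geom. Dyn. 10 (2016).

\bibitem{MM} D. Malicet and E. Militon, \emph{Random actions of homeomorphisms of Cantor sets embedded in a line and Tits alternative}, arXiv:2304.08070.

\bibitem{Mar} G. Margulis, \emph{Free subgroups of the homeomorphism group of the circle}, C. R. Acad. Sci. Paris 331 (2000).

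\bibitem{MBT} N. Matte Bon and M. Triestino, \emph{Groups of piecewise linear homeomorphisms of flows}, Compos. Math. 156 (2020).

\bibitem{Mon} N. Monod, \emph{Groups of piecewise projective homeomorphisms}, Proc. Natl. Acad. Sci. USA 110 (2013).

\bibitem{SWY} E. Shi, S. Wang and Y. Yu, \emph{Minimal sets of countable group actions on regular curves}, arXiv:2611.19898.

\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\end{thebibliography}

\end{document}
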